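\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\pg}{\mathrm{PG}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Classification of rank two commutative semifields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the finite commutative semifields of rank two over their middle
nucleus, with no restriction on the dimension or the centre. Each is isotopic to
a Dickson semifield, a Cohen--Ganley semifield or the Penttila--Williams
semifield. The proof rests on a congruence between the Frobenius conjugates of a
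quadratic form, and relies on earlier computer searches only for middle nuclei of
order $27$, $81$ and $243$. The classifications of semifield flocks, translation
ovoids of the parabolic quadric in four dimensions, and good eggs follow in odd
characteristic.
\end{abstract}

\section{Introduction and motivation}\label{sec:intro}

A \emph{semifield} is a finite algebra with an identity and no zero divisors whose
multiplication need not be associative; see~\cite{LaPo} for a survey. A
\emph{rank two commutative semifield} (R2CS) is a commutative semifield of
dimension two over its middle nucleus. These algebras are important in finite
geometry because the same data describe semifield flocks of a quadratic cone,
translation ovoids of a parabolic quadric, and good eggs~\cite{BaLa}.

Three constructions are known, due to Dickson~\cite{Di}, Cohen and
Ganley~\cite{CoGa}, and Penttila and Williams~\cite{PeWi}. Cohen and Ganley also
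proved that there is no R2CS of even order. Consider an R2CS of dimension $2n$
over its centre $\F_q$. Ball, Blokhuis and Lavrauw~\cite{BBL} showed that it is of
Dickson type if $q\ge 4n^2-8n+2$, and Lavrauw~\cite{La} roughly halved this bound
for prime $q$. Computer searches below the bound settled $n=3$
(see~\cite{BTV,BBL,LawPe}), and Lavrauw and Rodgers~\cite{LaRo} settled $n=4$ and
$(q,n)=(3,5)$. To our knowledge these are the strongest results available. For
each fixed odd $q$ they leave all but finitely many $n$ open.

We prove that the three constructions give every R2CS
(Theorem~\ref{thm:main}). The argument is free of computation except when $q=3$
and $n\le5$, where we quote~\cite{LawPe,LaRo}. Its starting point is a comparison
of the degrees of two polynomials that define the same function, in the spirit of
the polynomial proof of the Carlitz--McConnel theorem by Bruen and
Levinger~\cite{BrLe}. The outcome is membership in a Frobenius power of the
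maximal ideal, the condition familiar from Fedder's criterion~\cite{Fe}. To
control degenerate configurations we adapt Hamidoune's isoperimetric
method~\cite{Ha}, from which we take the word \emph{fragment}.

Section~\ref{sec:prelim} describes the model and the known examples.
Section~\ref{sec:relations} proves the congruence and the rank estimates that go
with it. These give the case $q\ge5$ in Section~\ref{sec:five}. The case $q=3$,
where further examples exist, occupies Sections~\ref{sec:local}
and~\ref{sec:three}. Section~\ref{sec:implications} gives the geometric
consequences.

\section{Preliminaries}\label{sec:prelim}

Let $K$ be a finite field of odd order. Identify $w=(A,B,C)\in K^3$ with the
polynomial $AX^2+2BX+C$, and put $Q(w)=B^2-AC$. An additive subgroup $W\le K^3$ of
order $|K|$ is an \emph{internal subspace} if $Q(w)$ is a non-square for every
nonzero $w\in W$. Equivalently, no nonzero $w\in W$ has a root in $\pg(1,K)$. The
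\emph{kernel} of $W$ is the largest subfield of $K$ over which $W$ is a vector
space.

We can write $W=\{(t,g(t),f(t)):t\in K\}$ with $f,g$ additive. Multiplying linear
polynomials and reducing modulo $W$ defines a commutative semifield $\bbS(W)$ on
$K^2$:
\[
 (x,y)\circ(u,v)=\bigl(xv+yu-2g(xu),\ yv-f(xu)\bigr).
\]
Every R2CS with middle nucleus $K$ arises in this way, and its centre is the
kernel of $W$~\cite{CoGa,BaLa}. Internal subspaces are \emph{equivalent} if they
are related by $\mathrm{GL}(2,K)$ acting on binary forms, by scalars and by field
automorphisms. Equivalent subspaces give isotopic semifields. With $\eta$ a
non-square, the known examples are
\begin{align}
 &\{(t,\,0,\,-\eta t^\theta)\}, &&\theta\in\mathrm{Aut}(K)
   &&\text{(Dickson; a field if $\theta=1$)},\label{eq:D}\\
 &\{(t,\,t^3,\,-\eta t^9-\eta^{-1}t)\}, &&\operatorname{char}K=3
   &&\text{(Cohen--Ganley)},\label{eq:CG}\\
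 &\{(t,\,t^{27},\,-t^9)\}, &&|K|=3^5
   &&\text{(Penttila--Williams)}.\label{eq:PW}
\end{align}
We use the following results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item[(i)] \textup{(Thas~\cite{Th87}.)} An internal subspace that does not span
$K^3$ is equivalent to~\eqref{eq:D}.
\item[(ii)] \textup{(\cite{LawPe} for $n=3$, \cite{LaRo} for $n=4,5$.)} If
$|K|=3^n$ with $3\le n\le5$, every internal subspace with kernel $\F_3$ is
equivalent to \eqref{eq:D}, \eqref{eq:CG} or~\eqref{eq:PW}.
\item[(iii)] \textup{(Blokhuis~\cite{Bl}.)} If $r$ is odd, a subset of $\F_{r^2}$
of size $r$ that contains $0$ and $1$, and whose differences are all squares, is
$\F_r$.
\item[(iv)] \textup{(Weil; see~\cite[Theorem~5.41]{LiNi}.)} If $\phi\in K[X]$ has
degree $d$ and is not a constant times a square, then
$|\sum_{x\in K}\chi(\phi(x))|\le(d-1)\sqrt{|K|}$, where $\chi$ is the quadratic
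character.
\end{enumerate}
\end{theorem}

From now on $W$ is an internal subspace that \emph{spans $K^3$}. Its kernel is
$\F_q$, and $|K|=q^n$, so $n\ge3$. Put $m=(q-1)/2$.

Let $s$ be an indeterminate, $\Omega$ an algebraic closure of $K(s)$, and
$V=W\otimes_{\F_q}\Omega$. The elements of $V^*$, called \emph{forms}, are the
$\F_q$-linear maps $W\to\Omega$. A subspace of $V^*$ is \emph{defined over} a
subfield $F$ if it is spanned by $F$-valued forms. For a form $x$ let $\sigma x$
be the form $w\mapsto x(w)^q$, and extend $\sigma$ semilinearly to polynomials on
$V$. Thus a polynomial $G$ and $\sigma G$ have the same degree, while $\sigma G$
and $G^q$ agree on $W$.

The coordinates $A,B,C$ span a $3$-dimensional subspace $P\le V^*$. \emph{A
subscript $i$ on one of the letters $A,B,C,P,Q,U,t,g,f,\tau$ denotes the image
under $\sigma^i$.} The objects $P_i$ and $Q_i$ depend only on the \emph{position}
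$i\in\Z_n$. For $J\subseteq\Z_n$ put
\[
 P_J=\sum_{i\in J}P_i,\qquad h(J)=\dim P_J-|J|.
\]
The function $h$ is submodular and invariant under translation, and it equals $2$
on singletons.

A \emph{tangent} of $Q$ is a form $t\in P$ such that $Q=g^2-tf$ for some
$g,f\in P$. Up to scalars, tangents are the evaluations at points of
$\pg(1,\Omega)$. The bilinear form on $P$ dual to $Q$ has $(g|g)=1$, $(t|f)=-2$,
and all other products of these basis vectors zero. Tangents are its isotropic
vectors, namely the nonzero $\alpha t+2\beta g+\gamma f$ with
$\beta^2=\alpha\gamma$. We call $t^\perp=\spn{t,g}$ the \emph{tangent plane} of
$t$, and use the same terms for each $Q_i$. If a tangent $t$ is $K$-valued, then
$t\colon W\to K$ is bijective. Hence
\begin{equation}\label{eq:basis}
 t_0,\dots,t_{n-1}\ \text{is a basis of }V^*.
\end{equation}
In this case we choose $g,f$ to be $K$-valued, and $W$ is equivalent to its image
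under $(t,g,f)$.

Write $G\equiv0$ if the polynomial $G$ lies in the ideal generated by the $q$th
powers of all forms, and likewise on subspaces of $V$. Two observations will be
used repeatedly. A homogeneous polynomial that agrees on $W$ with a polynomial of
smaller degree satisfies $G\equiv0$: take coordinates $x$ over $\F_q$ and reduce
modulo the $x^q-x$. Also, for independent forms $x_1,\dots,x_k$, we have
$G\,(x_1\cdots x_k)^{q-1}\equiv0$ if and only if $G\equiv0$ on the subspace
$x_1=\dots=x_k=0$.

\section{Relations between the conjugate quadrics}\label{sec:relations}

The following congruence is the source of all our restrictions on $W$.

\begin{proposition}\label{prop:key}
For every tangent $t$ of $Q$ and $2\le j\le(n+1)/2$,
\[
 Q_0^{m+1}(Q_1\cdots Q_{j-1})^m\,(t_jt_{j+1}\cdots t_{n-j})^{q-1}\equiv0 .
\]
\end{proposition}

\begin{proof}
On $W\setminus\{0\}$ we have $Q^{(q^n-1)/2}=-1$. So
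$Q^{(q^j+1)/2}=-Q^{(q^n+q^j)/2}$ on $W$, that is,
\[
 Q_0\prod_{i=0}^{j-1}Q_i^m=-Q_j\prod_{i=j}^{n-1}Q_i^m\qquad\text{on }W.
\]
Multiply both sides by $(t_j\cdots t_{n-j})^{q-1}$. The left side then has degree
$2+(n-j+1)(q-1)$.

Write $Q=g^2-tf$, so that $Q_i^m$ is congruent to $g_i^{q-1}$ modulo $t_i$. If $G$
is homogeneous and lies in the ideal $(t_i,g_i)$, it follows that
$G\,Q_i^mt_i^{q-1}\in(t_i^q,g_i^q)$. On $W$ this product therefore agrees with a
homogeneous element of $(t_{i+1},g_{i+1})$ of degree $\deg G+q-1$. Start with
$G=Q_j$ and apply this for $i=j,\dots,n-j$. We find that the right side agrees on
$W$ with a polynomial of degree $2+(n-j)(q-1)$, which is smaller than the degree
of the left side.
\end{proof}

To apply the proposition we need to know that the spaces $P_i$ do not overlap too
much. For the rest of this section we assume the following, which will be supplied
by induction.
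\begin{equation}\tag{H}
 \text{No internal subspace with kernel properly containing $\F_q$ spans $K^3$.}
\end{equation}

\begin{lemma}\label{lem:iso}
If $1\le|J|\le n-2$ then $h(J)\ge2$.
\end{lemma}

\begin{proof}
Let $\kappa\le1$ be the minimum of $h$ on nonempty proper subsets of $\Z_n$, and
let $J$ be a smallest set attaining it. We must show that $\kappa=1$ and
$|J|=n-1$. If a translate $J'$ of $J$ meets $J$ and $J\cup J'\ne\Z_n$,
submodularity gives $h(J\cap J')=\kappa$, so $J=J'$. Hence $J$ (if $|J|\le n/2$)
or its complement (otherwise) is a coset of a proper subgroup $H$. We may assume
that it is $H$ itself.

Put $e=|H|$ and $\F=\F_{q^{n/e}}$, and let $W'$ be the largest $\F$-subspace of
$W$. Then
\[
 h(H)=\dim_\F(\F W)-e,\qquad h(\Z_n\setminus H)=e-\dim_\F W' .
\]
Indeed, $P_H$ consists of the restrictions of the $\F$-linear maps
$K^3\to\Omega$. The zero space of $P_{\Z_n\setminus H}$ is the intersection of $V$
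with one eigenspace of $\F$ on $K^3\otimes\Omega$, and so is the corresponding
eigenspace of $W'\otimes\Omega$. As $W$ is not an $\F$-space, we get $\kappa=1$.
If $e=1$ we are done, since singletons have $h=2$. Suppose $e\ge2$.

We claim that there are an $\F$-space $W_1$ of dimension $e-1$ and vectors $v,v'$
such that $W_1,v,v'$ span $K^3$, and $W_1+\F x$ is an internal subspace for
$x=v,\ v',\ v+v'$.

If $J=\Z_n\setminus H$, take $W_1=W'$. For $x\in W\setminus W_1$, every element of
$W_1+\F x$ is an $\F$-multiple of an element of $W$, so $W_1+\F x$ is internal. By
(H) none of these spaces spans $K^3$. Hence $W_1$ spans a $1$-dimensional
$K$-space, and we choose $v,v'\in W$ independent modulo that space.

If $J=H$, then $\F W$ has dimension $e+1$. Let $\Lambda$ be the set of $\F$-linear
$\lambda\colon\F W\to\F$ with $\mathrm{Tr}_{\F/\F_q}\lambda(W)=0$. It has $|\F|$
elements. It is not of the form $\F\lambda$, since otherwise $W=\ker\lambda$. For
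each point of $\pg(1,K)$, the polynomials in $\F W$ vanishing there form a
$1$-dimensional $\F$-space complementary to $W$. A nonzero $\lambda\in\Lambda$
cannot vanish on this space, so $\ker\lambda$ is internal. Choose $\F$-independent
$\lambda_1,\lambda_2\in\Lambda$, and put $W_1=\ker\lambda_1\cap\ker\lambda_2$.
Choose $v,v'$ on which $(\lambda_1,\lambda_2)$ takes the values $(0,1)$ and
$(-1,0)$. The three spaces in the claim are then the kernels of $\lambda_1$,
$\lambda_2$ and $\lambda_1+\lambda_2$. This proves the claim.

By (H), $W_1$ spans a $1$-dimensional space $Kw$ with $w\in W_1$, and $w,v,v'$ is
a basis of $K^3$. Each $W_1+\F x$ is equivalent to~\eqref{eq:D} with
$\theta\ne1$, and it meets $Kw$ exactly in $W_1$. In~\eqref{eq:D} a nonzero
intersection of this kind has the order of the fixed field of $\theta$. So $e-1$
divides $e$. Thus $e=2$, the fixed field is $\F$, and $Q$ is a multiple of the
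norm $t^{1+\theta}$ on each of the three spaces. Therefore $Q/Q(w)$ has its Gram
matrix in the basis $w,v,v'$ over $\F$. All elements of $\F$ are squares in $K$,
so the determinant of $Q$ is a non-square. But this determinant is $-1/4$ up to
squares, a contradiction.
\end{proof}

A \emph{fragment} is a set $J$ with $1\le|J|\le n-2$ and $h(J)=2$.

\begin{lemma}\label{lem:cross}
If fragments $J,J'$ meet and $|J\cup J'|\le n-2$, then $J\cap J'$ and $J\cup J'$
are fragments, and $P_J\cap P_{J'}=P_{J\cap J'}$.
\end{lemma}

\begin{proof}
We have $\dim P_{J\cup J'}+\dim(P_J\cap P_{J'})=|J\cup J'|+|J\cap J'|+4$, and
$P_J\cap P_{J'}\supseteq P_{J\cap J'}$. Lemma~\ref{lem:iso} forces equality
throughout.
\end{proof}

We shall mostly apply Proposition~\ref{prop:key} to the generic tangent
$\tau=As^2+2Bs+C$. Put $s_i=s^{q^i}$ and $F_i=K(s_i)$. Then
$\tau_i=A_is_i^2+2B_is_i+C_i$, and $s_i$ has degree $q\ge3$ over $F_{i+1}$. Hence
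\begin{equation}\label{eq:descent}
 \text{a subspace defined over $F_{i+1}$ that contains $\tau_i$ contains $P_i$.}
\end{equation}
For an interval $S=[a,b]\subseteq[0,n-1]$ write $\spn{\tau_S}$ for the span of the
$\tau_l$ with $l\in S$. The next lemma is a version of Rado's theorem on
independent transversals~\cite{Ra}.

\begin{lemma}\label{lem:generic}
Let $Y\le V^*$ be defined over $F_{b+1}$, and let
$J=\{l\in S:P_l\subseteq Y+\spn{\tau_S}\}$. Then
\[
 Y+\spn{\tau_S}=(Y+P_J)\oplus\bigoplus_{l\in S\setminus J}\spn{\tau_l},
\]
and every $F_{b+1}$-valued form in $Y+\spn{\tau_S}$ lies in $Y+P_J$.
\end{lemma}

\begin{proof}
Let $x\in Y+\spn{\tau_S}$ be $F_{b+1}$-valued. It suffices to show that the
$\tau_l$ with $l\in S\setminus J$ are independent modulo $Y+P_J+\spn{x}$. If $l$
is the least index in a dependence, then $\tau_l$ lies in
$Y+P_J+\spn{x,\tau_{l+1},\dots,\tau_b}$. This space is defined over $F_{l+1}$,
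so~\eqref{eq:descent} gives $l\in J$, a contradiction.
\end{proof}

Taking $Y=0$ shows that the $\tau_l$ with $l\in S$ are independent, since
$h\ge0$ by~\eqref{eq:basis}. Taking $Y=P_I$ and using Lemma~\ref{lem:iso} gives
the following.

\begin{corollary}\label{cor:rank}
Let $I$ be a nonempty set of positions disjoint from $S$, with
$|I|+|S|\le n-2$. Then $P_I$ has dimension at least $|I|+2$ modulo
$\spn{\tau_S}$. Equality holds if and only if some fragment $J$ satisfies
$I\subseteq J\subseteq I\cup S$. In that case
\[
 \overline I=I\cup\{l\in S:P_l\subseteq P_I+\spn{\tau_S}\}
\]
is such a fragment, and $P_{\overline I}$ contains every $K$-valued form in
$P_I+\spn{\tau_S}$.
\end{corollary}

\section{Centres of order at least five}\label{sec:five}

For $j=2$, Proposition~\ref{prop:key} is a statement about two conics in a plane.

\begin{lemma}\label{lem:conics}
Let $q\ge5$, and let $G,G'$ be nondegenerate ternary quadratic forms over $\Omega$
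with $G^{m+1}G'^{\,m}\equiv0$. Then $G'$ is a multiple of $G$.
\end{lemma}

\begin{proof}
Place a common zero at $(0,0,1)$ and choose coordinates with
\[
 G=y^2-xz,\qquad G'=\alpha yz+\beta y^2-\gamma xz+\delta xy+\epsilon x^2 .
\]
Give $x,y,z$ the weights $2,1,0$. Every weight component of $G^{m+1}G'^{\,m}$ lies
in $(x^q,y^q,z^q)$. Note that $m+2\le q-1$, and that $m=-1/2$ in $\Omega$.

If $\alpha\ne0$, the lowest component contains $x^my^{m+2}z^{q-1}$ with
coefficient $\pm(m+1)\alpha^m\ne0$. So $\alpha=0$, and $\gamma\ne0$ by
nondegeneracy. The coefficient of $y^2(xz)^{q-1}$ is now
$\gamma^{m-1}(\gamma-\beta)/2$, so $\beta=\gamma$. If $\delta\ne0$, the next
component is a nonzero multiple of $G^{q-1}xy$, which contains
$x^{m+2}y^{q-2}z^{m+1}$. If $\delta=0\ne\epsilon$, it is a nonzero multiple of
$G^{q-1}x^2$, which contains $x^{m+2}y^{q-1}z^m$. Hence $G'=\gamma G$.
\end{proof}

\begin{theorem}\label{thm:five}
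An internal subspace whose kernel has order at least $5$ is equivalent
to~\eqref{eq:D}.
\end{theorem}

\begin{proof}
Otherwise choose a spanning $W$ with $q\ge5$ as large as possible, so that (H)
holds. On the $3$-dimensional space $\tau_2=\dots=\tau_{n-2}=0$, both $Q_0$ and
$Q_1$ are nondegenerate by Corollary~\ref{cor:rank}. Proposition~\ref{prop:key}
and Lemma~\ref{lem:conics} give $Q_1=\lambda Q_0$ there, with $\lambda\in F_2$.

If $n=3$ this space is $V$, so $Q^{q-1}$ is constant on $W\setminus\{0\}$. A
multiple of $Q$ is then a ternary quadratic form over $\F_q$ with no nontrivial
zero, which is impossible.

Let $n\ge4$. On the $4$-dimensional space $\Theta'$ given by
$\tau_3=\dots=\tau_{n-2}=0$, which is defined over $F_3$, we have
$Q_1-\lambda Q_0=\tau_2\ell$ for a form $\ell$ over $F_2$. Apply the derivation
$d/ds_2$, which vanishes on $F_3$, to the coefficients:
\[
 -\lambda'Q_0=\tau_2'\ell+\tau_2\ell'.
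\]
The forms $\tau_2,\tau_2'$ are independent on $\Theta'$ by
Corollary~\ref{cor:rank}. On $\tau_2=0$ the right side has rank at most $2$, so
$\lambda'=0$ and $\ell=c\tau_2$. Then $2c\tau_2'+c'\tau_2=0$, so $c=0$. Thus
$Q_1=\lambda Q_0$ on $\Theta'$, and $P_0+P_1$ has dimension $3$ there. This
contradicts Corollary~\ref{cor:rank}.
\end{proof}

\section{Three quadrics in five dimensions}\label{sec:local}

In this section and the next, $q=3$ and $n\ge6$. Hypothesis (H) holds by
Theorem~\ref{thm:five}. We take $S=[3,n-3]$, and $\overline I$ refers to this
interval. Put
\[
 E_i=\spn{\tau_i,\dots,\tau_{n-3}},\qquad E_{n-2}=0,\qquad E=E_3 .
\]
Let $\Theta$ be the $5$-dimensional zero space of $E$, and let $r(I)$ be the
dimension of $P_I$ on $\Theta$. For subsets $I$ of $\{0,1,2\}$ of sizes $1,2,3$,
Corollary~\ref{cor:rank} gives $r(I)=3$, $r(I)\ge4$ and $r(I)=5$ respectively.
Together with~\eqref{eq:descent} it also shows, for $i\in S$, that
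\begin{equation}\label{eq:three}
 \tau_i\notin Y+E_{i+1}\quad\text{if $Y$ is defined over $F_{i+1}$ and }
 \dim Y\le2 .
\end{equation}
Finally, for $i\in S$,
\begin{equation}\label{eq:plane}
 \parbox{0.8\textwidth}{a tangent plane that is defined over $F_i$ and contains a
 nonzero $F_{i+1}$-valued form is defined over $F_{i+1}$,}
\end{equation}
because its parameter lies in $\pg(1,F_i)$ and satisfies a quadratic equation over
$F_{i+1}$, while $[F_i:F_{i+1}]=3$.

\begin{lemma}\label{lem:tools}\leavevmode
\begin{enumerate}
\item[(i)] If $r(1,2)=4$ then $r(0,1)=4$.
\item[(ii)] Let $I\subset\{0,1,2\}$ satisfy $r(I)=|I|+2$, and let
$a\in\{0,1,2\}\setminus I$. If $\Pi=P_a\cap(P_I+E)$ is a tangent plane of $Q_a$,
then $\Pi=P_a\cap P_{\overline I}$. In particular $\Pi$ is defined over $K$, and
$\overline I\cup\{a\}$ is a fragment.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a smallest fragment $J$ with $\{1,2\}\subseteq J\subseteq\{1,2\}\cup S$.
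If $3\in J$, then $J\cap(J-1)$ is a smaller one by Lemma~\ref{lem:cross}. So
$3\notin J$, and $\{0,1\}\subseteq J-1\subseteq\{0,1\}\cup S$.

(ii) Let $i\le n-2$ be largest with $\Pi\subseteq P_{\overline I}+E_i$, and
suppose $i\in S$. Then $\Pi$ is defined over $F_i$. It contains the
$1$-dimensional space $P_a\cap(P_{\overline I}+E_{i+1})$, so it is defined over
$F_{i+1}$ by~\eqref{eq:plane}. Since $\tau_i\in P_{\overline I}+\Pi+E_{i+1}$,
\eqref{eq:descent} gives $i\in\overline I$. This contradicts the choice of $i$.
\end{proof}

Proposition~\ref{prop:key} with $j=3$ says that $Q_0^2Q_1Q_2\equiv0$ on $\Theta$.
We solve this congruence over the separable closure $F'$ of $F_3$. Note that $s_2$
still has degree $3$ over $F'$. The products $(\,|\,)$ below are those of $Q_0$.

\begin{lemma}\label{lem:types}
On $\Theta$, after scaling the quadrics, one of the following holds over $F'$.
Here $\{a,b\}=\{1,2\}$.
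\begin{enumerate}
\item[(A)] $Q_a=\ell^2-uu'$ and $Q_b=u^2-xx'$, where $u,u'$ are independent modulo
$P_0$, and $\ell,x,x'\in P_0$ satisfy $(\ell|\ell)=(x|x')=0$.
\item[(B)] $Q_i=y_i^2-\ell z_i$ for $i=0,1,2$, where $\ell,y_0,z_0,y_1,z_1$ is a
basis, $y_2=y_0+y_1$, and $z_2-z_0+z_1\in\spn{\ell,y_0}$.
\item[(C)] $P_b\cap P_0$ and $P_a\cap(P_0+P_b)$ are tangent planes of $Q_b$ and
$Q_a$. Their tangents $\ell_b,\ell_a$ lie in $P_0$, and $(\ell_a|\ell_b)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\tr$ on quadratic polynomials in $P_0$ by $\tr(xy)=(x|y)$. Writing $Q_0$
as a sum of three squares, one sees the following for homogeneous $G$ in $P_0$. If
$\deg G\le1$, then $Q_0^2G\equiv0$ only for $G=0$. If $\deg G=2$, then
$Q_0^2G\equiv0$ exactly when $\tr G=0$.

Choose forms $u,u'$ spanning a complement to $P_0$. Write $Q_i=R_i+L_i+M_i$, with
parts of degree $2,1,0$ in $u,u'$. The congruence gives
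\begin{gather}
 R_1R_2\in(u^3,u'^3),\qquad R_1L_2+R_2L_1\in(u^3,u'^3),\label{eq:c12}\\
 R_1\tr M_2+R_2\tr M_1+\tr(L_1L_2)=0 .\label{eq:c3}
\end{gather}
We may change $u,u'$ by elements of $P_0$.

Suppose some $R_a$ is nondegenerate. Arrange that $R_a=-uu'$ and $L_a=0$, so that
$M_a=\ell^2$. By~\eqref{eq:c12}, $L_b=0$ and $R_b$ has no term $uu'$. Also
$R_b\ne0$, because $r(0,b)\ge4$. So~\eqref{eq:c3} gives $\tr M_b=(\ell|\ell)=0$.
If $R_b$ were nondegenerate we would have $r(1,2)=4$ and $r(0,1)=5$, contrary to
Lemma~\ref{lem:tools}(i). So $R_b$ has rank $1$, and (A) holds.

Otherwise, \eqref{eq:c12} shows that $R_1,R_2$ are multiples of a single square
$u^2$. Suppose both are nonzero, and scale them to equal $u^2$. Complete the
square so that $L_1=-u'\ell$. By~\eqref{eq:c12}, $L_2=2ux+u'\ell$ for some
$x\in P_0$, and $\ell\ne0$ since $r(0,1,2)=5$. As both quadrics have rank $3$, we
can adjust $u'$ to get
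\[
 Q_1=u^2-\ell u',\qquad Q_2=(u+x)^2+\ell(u'+x'),\qquad x'\in P_0 .
\]
Now~\eqref{eq:c3} gives $(\ell|\ell)=(\ell|x)=0$ and $(x|x)+(\ell|x')=0$. Since
$r(0,1)=5$, Lemma~\ref{lem:tools}(i) shows that $x\notin\spn{\ell}$. So we can
scale $Q_0$ to be $x^2-\ell z_0$. Then $(x|x)=(\ell|z_0)=1$, and hence
$x'+z_0\in\ell^\perp=\spn{\ell,x}$. This is (B), with $y_0=x$, $y_1=u$ and
$z_1=u'$.

It remains to treat $R_b=0$. The zero space of $P_0$ is then totally isotropic for
$Q_b$, and $P_b$ does not vanish on it. So $P_b\cap P_0$ is a tangent plane, and
$L_b=u_b\ell_b$ with $\ell_b$ its tangent and $0\ne u_b\in\spn{u,u'}$. If also
$R_a=0$, then likewise $L_a=u_a\ell_a$, where $u_a,u_b$ are independent because
$r(0,1,2)=5$. If instead $R_a=u^2$, then~\eqref{eq:c12} gives $u_b\in\spn{u}$, and
as above we can arrange that $Q_a=u^2-\ell_au'$ with $0\ne\ell_a\in P_0$. In both
cases~\eqref{eq:c3} gives $(\ell_a|\ell_b)=0$, and (C) holds.
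\end{proof}

\begin{lemma}\label{lem:B}
Case \textup{(B)} does not occur.
\end{lemma}

\begin{proof}
Suppose it does. Regard $y_j,z_j$ as elements of $P_j\le V^*$. Let $\ell_j\in P_j$
represent $\ell$, and put $\Pi_j=\spn{\ell_j,y_j}$. Since $r(0,1)=5$, the pair
$(\ell_0,\ell_1)$ is, up to a scalar, the only pair in $P_0\times P_1$ whose
difference lies in $E$.

Applying $\sigma^{-1}$ to $\ell_1-\ell_2\in E$ shows that
$\sigma^{-1}\ell_1-\sigma^{-1}\ell_2=\alpha\tau_2$ on $\Theta$, for some $\alpha$.
If $\alpha\ne0$, then $\tau_2$ is the sum of a tangent of $Q_0$ and a tangent of
$Q_1$. Now $\tau_2$ is a multiple of $\ell+2Xy_2+X^2z_2$, where $X$ has degree $3$
over $F'$. Write $z_2=z_0-z_1+2cy_0+c'\ell$. The two summands must be
\[
 \alpha_0\ell+2X(1+cX)y_0+X^2z_0,\qquad \alpha_1\ell+2Xy_1-X^2z_1,
\]
with $\alpha_0+\alpha_1=1+c'X^2$. They are tangents only if $\alpha_0=(1+cX)^2$
and $\alpha_1=-1$. This gives a nontrivial equation of degree at most $2$ for $X$,
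which is impossible. So $\alpha=0$, and $(\ell_1,\ell_2)$ is a multiple of
$(\sigma\ell_0,\sigma\ell_1)$.

Let $i\le n-2$ be largest such that
\[
 \ell_0-\ell_1\in E_i\qquad\text{and}\qquad y_0+y_1-y_2\in\spn{\ell_0}+E_i .
\]
If $i=n-2$, then $\spn{\ell_0}=P_0\cap P_1$ is defined over $K$ and fixed by
$\sigma$, contrary to~\eqref{eq:basis}. So $i\in S$. As
$\spn{\ell_0}=P_0\cap(P_1+E_i)$ is defined over $F_i$, the spaces
$\spn{\ell_1},\spn{\ell_2},\Pi_1,\Pi_2$ are defined over $F_{i+1}$. Moreover
$\ell_1-\ell_2\in\sigma E_i\cap E=E_{i+1}$.

Suppose $\ell_0-\ell_1\notin E_{i+1}$. Using this relation to eliminate $\tau_i$
from the other, we see that $P_0\cap(\Pi_1+\Pi_2+E_{i+1})$ is nonzero. By (B) it
lies in $\Pi_0$. So $\Pi_0$ and $\spn{\ell_0}$ are defined over $F_{i+1}$
by~\eqref{eq:plane}. But $\tau_i\in\spn{\ell_0,\ell_1}+E_{i+1}$, contrary
to~\eqref{eq:three}.

Thus $\ell_0-\ell_1\in E_{i+1}$, and after a common scaling all the $\ell_j$ are
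$F_{i+1}$-valued. Choose $\tilde y_j,\tilde z_j\in P_j$ over $F_{i+1}$ with
$\tilde y_j^2-\ell_j\tilde z_j$ proportional to $Q_j$. For some nonzero $\mu_j$ we
have $y_j\in\mu_j\tilde y_j+\spn{\ell_j}$ and $z_j\in\mu_j^2\tilde z_j+\Pi_j$. The
point $\mu=(\mu_0:\mu_1:\mu_2)$ is determined by the condition
\[
 y:=\mu_0\tilde y_0+\mu_1\tilde y_1-\mu_2\tilde y_2\in\spn{\ell_0}+E_i,
\]
so it is defined over $F_i$. The choice of $i$ gives
$\tau_i\in\spn{\ell_0,y}+E_{i+1}$.

The space $Z=\Pi_0+\Pi_1+\Pi_2+E_{i+1}$ is defined over $F_{i+1}$ and contains
$\tau_i$. By (B), $\nu=(\mu_0^2:-\mu_1^2:-\mu_2^2)$ is the only point with
$\sum\nu_j\tilde z_j\in Z+E$. Apply Lemma~\ref{lem:generic} to $Z$ and the
interval $[3,i-1]$. It places $\sum\nu_j\tilde z_j$ in a subspace $Z+P_J$ of
$Z+E$, and this subspace is defined over $F_{i+1}$. So $\nu$ is defined over
$F_{i+1}$. Since $[F_i:F_{i+1}]=3$, so is $\mu$. This
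contradicts~\eqref{eq:three}.
\end{proof}

\begin{lemma}\label{lem:A}
In case \textup{(A)} we have $a=1$. Moreover, there are a tangent plane $U$ of $Q$
defined over $K$ and a fragment $J\subseteq[3,n-4]$ with $U_1\subseteq P_J$.
\end{lemma}

\begin{proof}
Suppose $a=2$. Then $Q_0^2Q_1\equiv Q_0^2u^2$, so Proposition~\ref{prop:key} with
$j=2$ gives $Q_0^2u^2\tau_2^2\tau_{n-2}^2\equiv0$ on $\Theta$. Here $\tau_2$ is a
multiple of $u+2X\ell+X^2u'$ with $X$ of degree $3$ over $F'$. Also
$\tau_{n-2}=\gamma u+\delta u'+v$ over $F'$, with $v\in P_0$. On $u=\tau_2=0$ we
have $u'=\ell/X$, so $v+\delta\ell/X$ is isotropic. Hence
$(v|v)=\delta(v|\ell)=0$. If $\delta\ne0$, then $v\in\spn{\ell}$ and
$\tau_{n-2}\in P_2+E$. If $\delta=0$, then $\tau_{n-2}\in P_0+P_1+E$, where
$r(0,1)=4$. Both contradict Corollary~\ref{cor:rank} for the interval $[3,n-2]$.

So $a=1$. Then $r(0,2)=4$ and $r(0,1)=5$, and therefore $r(1,2)=5$. On $\Theta$
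the space $P_1\cap(P_0+P_2)=\spn{\ell,u}$ is a tangent plane of $Q_1$. By
Lemma~\ref{lem:tools}(ii) it is $U_1$ for a tangent plane $U$ over $K$. The
tangent $t$ of $U$ satisfies $\spn{t_1}=\spn{u}$ on $\Theta$.

Since $t_1\in P_2+E$, we have $t_0\in P_1+\spn{\tau_2,\dots,\tau_{n-4}}$. If
$\tau_2$ occurred in this relation, \eqref{eq:descent} would give
$P_2\subseteq P_1+\spn{t_0}+E$, contrary to $r(1,2)=5$. On $\Theta$ we have
$P_0\cap P_1=\spn{\ell}$, so
\[
 t_0\in U_1+\spn{\tau_3,\dots,\tau_{n-4}} .
\]
Suppose $t_0\notin U_1$, and apply Lemma~\ref{lem:generic} to the $3$-dimensional
space $Y=U_1+\spn{t_0}$. It gives $J\subseteq[3,n-4]$ with $\dim(Y+P_J)\le|J|+2$.
Then $J$ is nonempty, so it is a fragment with $Y\subseteq P_J$, as required.

It remains to exclude $t_0\in U_1$. In this case we can write $Q=g^2-tf$ with
$g=ct_{-1}$. Then $\spn{g_2}=\spn{u}$ on $\Theta$. Comparing the two expressions
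for $Q_2$ gives $\spn{t_2,f_2}=\spn{x,x'}$ there. Hence $t_2,f_2\in P_J$ for the
fragment $J=\overline{\{0\}}$. This space has dimension $|J|+2$ and contains $t_l$
for all $l\in J\cup(J-1)\cup\{2\}$.

If $J=\{0\}$, then $P=\spn{t_{-1},t_0,t_2}$. So $t_2$ occurs in $f$ and $t_4$
occurs in $f_2\in P$, which is impossible for $n\ge6$. Otherwise, counting with
\eqref{eq:basis} gives $J=\{0\}\cup[3,k]$ with $3\le k\le n-3$, and
$P_J=\spn{t_{-1},t_0,t_2,\dots,t_k}$. This space contains $f_l$ for
$l\in\{0\}\cup[2,k]$. If $t_i$ occurs in $f$, then for all these $l$
\[
 i+l\notin\{1\}\cup[k+1,n-2].
\]
The values $l\in[2,k]$ exclude $i\in[1,n-4]$ and $i\in[1-k,-1]$. So
$f=\lambda t_{-3}+\mu t_0$, where $\lambda\ne0$ because $\dim P=3$. The value
$l=0$ and the exclusion of $[1-k,-1]$ then force $k=3$ and $n=6$.

Apply Proposition~\ref{prop:key} to $t$ with $j=2$. On $t_2=t_3=t_4=0$ it gives
\[
 (c^2t_5^2-\mu t_0^2)^2(c^6t_0^2-\mu^3t_1^2)\equiv0,
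\]
so $\mu=0$. Putting $t=y^3$, we get $Q=y^2(c^2-\lambda y^{82})$. As
$\gcd(82,728)=2$, the element $c^2-\lambda z^2$ is a non-square for every nonzero
$z\in K$. This is impossible, since the affine conic $v^2+\lambda z^2=c^2$ has
more than two points.
\end{proof}

We collect what has been proved.

\begin{proposition}\label{prop:summary}
For some $\{a,b\}=\{1,2\}$, both $\overline{\{0,b\}}$ and
$\overline{\{0,b\}}\cup\{a\}$ are fragments. There are a tangent plane $U$ of $Q$
over $K$ and a fragment $T$ with $U\subseteq P_T$, such that $T$ is disjoint from
$\{k,k+1,k+3,k+4\}$ for $k=-3$ or $k=-4$. If $b=1$, then case \textup{(C)} holds
and $U_1=P_1\cap P_{\overline{\{0\}}}$.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:tools}(ii) in both remaining
cases. In case (A), take $T=J-1$ with $J$ as in Lemma~\ref{lem:A}. In case (C),
apply Lemma~\ref{lem:tools}(ii) to $I=\{0\}$, and take $U_b=P_b\cap P_{\overline I}$
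and $T=\overline I-b$.
\end{proof}

\section{Centre of order three}\label{sec:three}

Let $U=\spn{t,g}$ and $T$ be as in Proposition~\ref{prop:summary}, where $t$ is
the tangent of $U$.

\begin{lemma}\label{lem:single}
We have $U\subseteq P_e$ for some position $e\ne0$.
\end{lemma}

\begin{proof}
Shrink $T$ to a minimal fragment with $U\subseteq P_T$. Let $i\in T$, so that
$U_i\subseteq P_T\cap P_{T+i}$. If $T$ meets $T+i$ and $|T\cup(T+i)|\le n-2$, then
Lemma~\ref{lem:cross} gives $U\subseteq P_{T\cap(T-i)}$. The fragment
$T\cap(T-i)$ is smaller than $T$, because $i\notin T+i$. Thus
\begin{equation}\label{eq:sumfree}
 i\in T\ \text{ and }\ |T\cup(T+i)|\le n-2\quad\Longrightarrow\quad
 T\cap(T+i)=\emptyset .
\end{equation}
Choose $i\in T$ with least absolute value $d$. The complement of $T$ contains two
pairs with difference $d$. They are $(k,k+1)$ and $(k+3,k+4)$ if $d=1$; $(-3,-1)$
and $(-1,1)$ if $d=2$; and $(-1,d-1)$ and $(-2,d-2)$ if $d\ge3$.
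So~\eqref{eq:sumfree} applies and gives $2|T|\le n-2$. It therefore applies to
every $i\in T$.

Suppose $|T|\ge2$. The sets $T+i$ with $i\in T$ meet pairwise and avoid $T$, so
their union $Z$ is a fragment. The space $P_Z$ contains $t_l$ for all
$l\in Z\cup T$. Hence $|T|=2$ by~\eqref{eq:basis}, say $T=\{i,j\}$. Now
$|T\cup Z|\le5$. If $n=6$, then $T=\{k+2,k+5\}$ and $|T\cup Z|=4$. In all cases
Lemma~\ref{lem:iso} gives
\[
 2\le h(T\cup Z)=4-\dim(P_T\cap P_Z).
\]
As $P_T\cap P_Z$ contains $U_i$ and $U_j$, these planes coincide. So
$U\subseteq P_{j-i}$.
\end{proof}

\begin{lemma}\label{lem:period}
We have $U\ne U_e$ for every position $e\ne0$.
\end{lemma}

\begin{proof}
If $U=U_e$, then $U$ contains $t_0,t_e,t_{2e}$, so $e=n/2$. Let $\F=\F_{3^e}$, and
denote conjugation over $\F$ by a bar. Use $t$ as a coordinate on $W$, and write
$Q=c^2\bar t^{\,2}-tf(t)$ with $c\ne0$. Decompose $f=\sum_{j=0}^{e-1}\phi_j$ with
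$\phi_j\in\spn{t_j,t_{j+e}}$, and put $G=c^2\bar t^{\,2}-t\phi_0$. For $t\ne0$ and
$u\in\F^*$,
\[
 Q(ut)/u=uG-\sum_{j\ge1}u^{3^j}t\phi_j .
\]
The right side is additive in $u$, and it is a non-square for $u\ne0$. By
Theorem~\ref{thm:known}(iii) its image is $Q(t)\F$. Hence $G$ and all the
$t\phi_j$ with $j\ge1$ take values in $Q(t)\F$.

Since $\dim P=3$, some $\phi=\phi_j$ with $j\ge1$ is nonzero. We have
$G\bar t\bar\phi=\bar Gt\phi$ on $K$. Reduce both sides by $t_i^3=t_{i+1}$ and
compare the terms of degree $2$ in the $t_i$. This gives the polynomial identity
$c^2t_{e+1}\bar\phi=\bar c^2t_1\phi$. So $\phi=\beta\bar t^{\,3}$ with
$\beta/c^2\in\F^*$. Then $t\phi=\beta(t\bar t)\bar t^{\,2}$ is a nonzero square in
$K$, which cannot lie in $Q(t)\F$.
\end{proof}

\begin{theorem}\label{thm:three}
If $W$ spans $K^3$, has kernel $\F_3$ and has dimension $n\ge6$, then $W$ is
equivalent to~\eqref{eq:CG}.
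\end{theorem}

\begin{proof}
Take $e$ as in Lemma~\ref{lem:single}. By Lemmas~\ref{lem:iso}
and~\ref{lem:period}, $P_0\cap P_e=U$ and $P_0\cap P_{-e}=U_{-e}$ are distinct
planes. In particular $P_0\subseteq P_e+P_{-e}$.

Call an arithmetic progression with difference $e$ an \emph{arc}. Adjoining to a
set a position that differs by $e$ from one of its elements does not increase $h$.
Adjoining a position both of whose neighbours belong to the set decreases $h$. So
arcs have $h\le2$, and the subgroup generated by $e$ has $h\le1$. By
Lemma~\ref{lem:iso} this subgroup is $\Z_n$. We arrange the positions on a circle
in steps of $e$, and record three facts.
\begin{enumerate}
\item[(1)] \emph{A fragment with at most $n-3$ elements is an arc.} Otherwise,
filling its shortest gap gives a set with $h\le1$ that omits at least two
positions.
\item[(2)] \emph{Let $J$ be an arc and $i\notin J$. If at least two positions lie
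between $J$ and $i$ on one side, then $P_J\cap P_i\subseteq P_l$ for every $l$ on
the path from the end of $J$ to $i$ on the other side.} This is
Lemma~\ref{lem:cross}, applied to two arcs meeting in $l$.
\item[(3)] \emph{If $i$ has distance at least $3$ from the arc $J$ on both sides,
then $P_J$ contains no $K$-valued tangent of $Q_i$.} By (2), such a tangent $x$
would lie in four consecutive spaces $P_l$. Three consecutive ones meet in
dimension at most $1$. So $\sigma^ex\in\spn{x}$, contrary to~\eqref{eq:basis}.
\end{enumerate}

Let $c<n/2$ be the distance on the circle between the positions $0$ and $1$. It is
coprime to $n$. The five positions $0,\pm1,\pm2$ have the cyclic order
\[
 \begin{array}{ll}
 0,\,1,\,2,\,-2,\,-1 &\text{if }c<n/4,\\
 0,\,1,\,-2,\,2,\,-1 &\text{if }n/4<c<n/3,\\
 0,\,-2,\,1,\,-1,\,2 &\text{if }n/3<c<n/2 .
 \end{array}
\]
Let $D$ be the complement of $\overline{\{0,b\}}$. By (1) it is an arc containing
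$a,-1,-2$ but not $0,b$. By (1) and Proposition~\ref{prop:summary}, either $a$ is
an end of $D$ or $|D|=3$. We get $b=1$ in the first two orders and $b=2$ in the
third. In the last two orders, $a$ is interior to the arc from $-2$ to $-1$, which
lies in $D$ and has $c+1$ elements. So $c=2$ there. This gives $n=7$ in the second
order and $n=5$ in the third, which is therefore excluded.

Thus $b=1$ and case (C) holds. The fragment $J=\overline{\{0\}}$ is an arc not
containing $\pm1$. By Lemma~\ref{lem:tools}(ii) and Corollary~\ref{cor:rank},
$P_J$ contains $U_1$ and a $K$-valued tangent $t'$ of $Q_2$. The elements of $P_0$
that represent $t_1$ and $t'$ on $\Theta$ are orthogonal.

Suppose $n=7$ and $c=2$. The circle is $0,4,1,5,2,6,3$, and $J\subseteq\{3,0,4\}$.
By (2), $U_1\subseteq P_4$ and $t'\in P_3$. By (3), $t'\notin P_0$. Hence
$U=P_0\cap P_3$ and $P_3=U+\spn{t'}$. There is $x\in U$ with
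$t'-x\in\spn{\tau_3}$, and by~\eqref{eq:three} the space $\spn{x}$ is not defined
over $F_4$. Similarly there is an $F_4$-valued $y\in P_0\cap P_4$ with
$t_1-y\in\spn{\tau_4}$. The space $U\cap y^\perp$ is defined over $F_4$ and
contains $x$, so it equals $U$. Thus $y\in\spn{t_0}$, and
$\tau_4\in\spn{t_0,t_1}$, contrary to~\eqref{eq:three}.

So $c<n/4$. The position $2$ has distance at least $c+1$ from $J$ on both sides,
and (3) gives $c=1$. Hence $J=\{0\}$ and $U_1\subseteq P_0$. Then
$U_2\subseteq P_1$, so the tangent plane of $t'$ is $U_2$ and $t_2\in P_0$. It
follows that $P=\spn{t_0,t_1,t_2}$ and $U_1=P_0\cap P_1=\spn{t_1,t_2}$. Up to
equivalence we may therefore write
\[
 W=\{(t,\ t^3,\ -\eta t^9-\beta t^3-\gamma t)\},\qquad
 Q=t^2(\eta t^8+t^4+\beta t^2+\gamma),
\]
with $\eta\ne0$. Since $3^n-2>7\cdot3^{n/2}$, Theorem~\ref{thm:known}(iv) shows
that the polynomial in brackets is $\eta$ times a square. Comparing coefficients,
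it equals $\eta(t^4-\eta^{-1})^2$. So $\beta=0$, $\gamma=\eta^{-1}$, and $\eta$ is
a non-square.
\end{proof}

Combining Theorems~\ref{thm:five} and~\ref{thm:three} with
Theorem~\ref{thm:known}(i),(ii), and with the result of Cohen and Ganley in even
characteristic, we obtain the classification.

\begin{theorem}\label{thm:main}
Every internal subspace is equivalent to \eqref{eq:D}, \eqref{eq:CG}
or~\eqref{eq:PW}. Consequently, every rank two commutative semifield is isotopic
to a Dickson semifield, a Cohen--Ganley semifield, or the Penttila--Williams
semifield of order $3^{10}$. If its centre has more than three elements, it is of
Dickson type.
\end{theorem}

\section{Implications of the classification}\label{sec:implications}

Each statement below follows from Theorem~\ref{thm:main} through a known
correspondence. Here $q$ is any odd prime power.

\subsection{Semifield flocks}

A flock partitions the points of a quadratic cone in $\pg(3,q)$, other than the
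vertex, into $q$ conics. It is a \emph{semifield flock} if the planes of these
conics can be given equations $AX_0+2BX_1+CX_2+X_3=0$, for the cone
$X_0X_2=X_1^2$, whose triples $(A,B,C)$ form an additive group. Such groups are
exactly the internal subspaces of $\F_q^3$~\cite{Th87,BBL}.

\begin{corollary}
A semifield flock in $\pg(3,q)$ is linear, of Kantor--Knuth type, of Cohen--Ganley
type (with $q$ a power of $3$), or of Penttila--Williams type (with $q=3^5$).
\end{corollary}

\subsection{Ovoids of the parabolic quadric}

An ovoid of $Q(4,q)$ is a \emph{translation ovoid} if some group of collineations
fixes one of its points and every line of the quadric through that point, and is
regular on its other points. Translation ovoids correspond to semifield
flocks~\cite{BTV,Lu}.

\begin{corollary}
A translation ovoid of $Q(4,q)$ is an elliptic quadric, a Kantor ovoid, a
Thas--Payne ovoid or the Penttila--Williams ovoid. Only the first two occur in
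characteristic greater than $3$.
\end{corollary}

\subsection{Eggs}

An egg of $\pg(4n-1,q)$ is \emph{good} if it has an element such that each
$(3n-1)$-space spanned by that element and two others contains $q^n+1$ elements of
the egg. Good eggs correspond to semifield flocks in $\pg(3,q^n)$ whose kernel
contains $\F_q$~\cite{Th99,LaPe}.

\begin{corollary}
A good egg of $\pg(4n-1,q)$ is elementary, or of Kantor--Knuth, Cohen--Ganley or
Penttila--Williams type. If $q>3$, it is elementary or of Kantor--Knuth type.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{BBL} S. Ball, A. Blokhuis and M. Lavrauw, On the classification of
semifield flocks, \emph{Adv. Math.} 180 (2003), 104--111.

\bibitem{BaLa} S. Ball and M. Lavrauw, Commutative semifields of rank 2 over their
middle nucleus, in \emph{Finite Fields with Applications to Coding Theory,
Cryptography and Related Areas}, Springer, 2002, 1--21.

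\bibitem{BTV} I. Bloemen, J. A. Thas and H. Van Maldeghem, Translation ovoids of
generalized quadrangles and hexagons, \emph{Geom. Dedicata} 72 (1998), 19--62.

\bibitem{Bl} A. Blokhuis, On subsets of $GF(q^2)$ with square differences,
\emph{Indag. Math.} 46 (1984), 369--372.

\bibitem{BrLe} A. Bruen and B. Levinger, A theorem on permutations of a finite
field, \emph{Canad. J. Math.} 25 (1973), 1060--1065.

\bibitem{CoGa} S. D. Cohen and M. J. Ganley, Commutative semifields, two
dimensional over their middle nuclei, \emph{J. Algebra} 75 (1982), 373--385.

\bibitem{Di} L. E. Dickson, On commutative linear algebras in which division is
always uniquely possible, \emph{Trans. Amer. Math. Soc.} 7 (1906), 514--522.

\bibitem{Fe} R. Fedder, $F$-purity and rational singularity, \emph{Trans. Amer.
Math. Soc.} 278 (1983), 461--480.

\bibitem{Ha} Y. O. Hamidoune, An isoperimetric method in additive theory,
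\emph{J. Algebra} 179 (1996), 622--630.

\bibitem{La} M. Lavrauw, Sublines of prime order contained in the set of internal
points of a conic, \emph{Des. Codes Cryptogr.} 38 (2006), 113--123.

\bibitem{LaPe} M. Lavrauw and T. Penttila, On eggs and translation generalised
quadrangles, \emph{J. Combin. Theory Ser. A} 96 (2001), 303--315.

\bibitem{LaPo} M. Lavrauw and O. Polverino, Finite semifields, in \emph{Current
Research Topics in Galois Geometry}, Nova Science, 2011.

\bibitem{LaRo} M. Lavrauw and M. Rodgers, Classification of 8-dimensional rank two
commutative semifields, arXiv:1606.06151 (2016).

\bibitem{LawPe} M. Law and T. Penttila, Classification of flocks of the quadratic
cone over fields of order at most 29, \emph{Adv. Geom.}, special issue (2003),
S232--S244.

\bibitem{LiNi} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd ed.,
Cambridge University Press, 1997.

\bibitem{Lu} G. Lunardon, Flocks, ovoids of $Q(4,q)$ and designs, \emph{Geom.
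Dedicata} 66 (1997), 163--173.

\bibitem{PeWi} T. Penttila and B. Williams, Ovoids of parabolic spaces,
\emph{Geom. Dedicata} 82 (2000), 1--19.

\bibitem{Ra} R. Rado, A theorem on independence relations, \emph{Quart. J. Math.
Oxford} 13 (1942), 83--89.

\bibitem{Th87} J. A. Thas, Generalized quadrangles and flocks of cones,
\emph{European J. Combin.} 8 (1987), 441--452.

\bibitem{Th99} J. A. Thas, Generalized quadrangles of order $(s,s^2)$, III,
\emph{J. Combin. Theory Ser. A} 87 (1999), 247--272.

\end{thebibliography}
\end{document}
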